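\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\h}{\tfrac12}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The fourth moment and the sign of central derivatives]{The fourth moment of holomorphic Hecke cusp forms and the sign of central derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zenz bounded the fourth moment of a holomorphic Hecke cusp form of weight $k$ by a constant, assuming the Riemann Hypothesis for $L$-functions of degrees $8$ and $3$. We prove that this moment is $O(\log k)$ as soon as the central derivatives $L'(1/2,g)$ of degree $2$ $L$-functions with odd sign are nonnegative. The proof rests on an unconditional identity, which we obtain by differentiating a spectral reciprocity formula. We also show that the moment is bounded under the Riemann Hypothesis in degree $2$ and any subconvex bound for twisted symmetric squares.
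\end{abstract}

\maketitle

\section{Introduction}
The random wave model predicts that a holomorphic Hecke cusp form of large weight is distributed like a complex Gaussian. Let $B_k$ be a Hecke basis of the cusp forms of weight $k$ for $\SL_2(\mathbb Z)$, and let $\mathbb X=\SL_2(\mathbb Z)\backslash\mathbb H$. For $f\in B_k$ put $F(z)=y^{k/2}f(z)$, scaled so that $\int_{\mathbb X}|F|^2\,dx\,dy/y^2=1$, and define
$$M(f):=\frac{\pi}{3}\int_{\mathbb X}|F(z)|^4\,\frac{dx\,dy}{y^2}.$$
Blomer, Khan and Young \cite[Conjecture 1.2]{BKY} conjectured that $M(f)$ tends to the Gaussian value $2$ as $k\to\infty$.

Watson's formula \cite{Wat} expresses $M(f)$ as an average over $g\in B_{2k}$ of the central values of
$$L(s,f\times f\times g)=L(s,\sym^2f\times g)\,L(s,g).$$
The conductor is the sixth power of the size of the family, so the problem is harder than its analogue for Maass forms. That analogue was settled under the Lindel\"of Hypothesis by Buttcane and Khan \cite{BuK}, and an unconditional proof is announced in \cite{RW}.

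For holomorphic forms, Khan \cite{Kha} proved the conjecture on average over $f$ and $k$, and Huang \cite{Hua} conditionally evaluated the joint mass of two distinct forms. For an individual form, Blomer, Khan and Young proved $M(f)\ll k^{1/3+\epsilon}$. Their argument gives $M(f)\ll k^\epsilon$ under the Lindel\"of Hypothesis for $L(1/2,g)$. The only individual bound below $k^\epsilon$ that we know of is due to Zenz \cite{Zen}. He proved $M(f)\ll1$ under the Riemann Hypothesis (RH) for $L(s,\sym^2f)$ and for all the degree $8$ functions $L(s,f\times f\times g)$.

Our main result replaces these assumptions by a sign condition in degree $2$ that does not involve $f$.

\begin{thm}\label{main}
Suppose that $L'(1/2,g)\geq0$ for all $g\in B_\ell$ with $\ell\equiv2\pmod 4$ and $\ell<2k$. Then every $f\in B_k$ satisfies
$$M(f)\leq 6\log k+8\frac{L'}{L}(1,\sym^2f)-7.$$
In particular $M(f)\ll\log k$, with an absolute implied constant.
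\end{thm}

For these $g$ we have $L(1/2,g)=0$ and $L(1,g)>0$. The hypothesis therefore holds if $L(s,g)$ has no \emph{real} zero in $(1/2,1)$. Nothing is assumed about complex zeros, about the size of any $L$-value, or about $L$-functions of degree greater than $2$. By Zhang's formula \cite{Zha}, the same sign is predicted by the conjectural positivity of heights of Heegner cycles.

Our second result removes the logarithm, still without any assumption in degree $6$ or $8$.

\begin{thm}\label{second}
Let $0<\delta<1/2$, $B\geq1$ and $f\in B_k$. Suppose that RH holds for $L(s,g)$ for all $g\in B_{2k}$, and that
\begin{equation}\label{subconvex}
|L(\h+it,\sym^2f\times\chi)|\leq k^{1/2-\delta}\big(2q(1+|t|)\big)^B
\end{equation}
for all $t\in\mathbb R$ and all primitive characters $\chi$ modulo $q\geq1$. Then $M(f)\ll_{\delta,B}1$.
\end{thm}

The first assumption is part of Zenz's. The second asks for some power saving in $k$ over convexity. It follows from RH in degree $3$, although the twists mean that it is not formally contained in Zenz's hypotheses. We do not prove the asymptotic $M(f)\to2$, and both theorems remain conditional. The identity behind Theorem \ref{main}, stated as Theorem \ref{identity} below, is unconditional.

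The reciprocity formula in Section \ref{sec:main} is of the type found by Blomer, Li and Miller \cite{BLM} and by Blomer and Khan \cite{BK}, following Kuznetsov and Motohashi. The cancellation between Bessel and Voronoi kernels for weights near $2k$ was observed in \cite{BKY}. What is new is that we apply reciprocity to a family in which every central value vanishes, differentiate, and find that all the resulting weights have the same sign. Theorem \ref{second} uses the method of Soundararajan \cite{Sou} and Harper \cite{Har}, as \cite{Zen} does, but we apply it only to the factor $L(1/2,g)$.

\section{Notation}
Throughout, $k\geq12$ is even and $K=k-1$. We write $e(x)=e^{2\pi ix}$, $(x)_n=x(x+1)\cdots(x+n-1)$ and $\psi=\Gamma'/\Gamma$, and $\gamma$ is Euler's constant. The symbol $\int_{(\sigma)}$ denotes integration upwards along the line with real part $\sigma$. A star on a sum restricts it to reduced residues, and $S(m,n;c)$ is the Kloosterman sum. The harmonic average is
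$$\sumh_{g\in B_\ell}X(g):=\frac{2\pi^2}{\ell-1}\sum_{g\in B_\ell}\frac{X(g)}{L(1,\sym^2g)}.$$

\section{$L$-functions}
Put $L_f(s)=L(s,\sym^2f)$, and let $A(m,n)=A(n,m)$ be the Fourier coefficients of $\sym^2f$. By Deligne's bound, $A(m,n)\ll(mn)^\epsilon$ and $-1\leq A(p,1)\leq3$. The Hecke relations give
\begin{equation}\label{hecke}
\sum_{d}\frac{A(d,n)}{d^z}=L_f(z)\sum_{r\mid n}\frac{\mu(r)A(n/r,1)}{r^z},\qquad
D(s,w):=\sum_{d,n}\frac{A(d,n)}{d^{2s}n^{s+w}}=\frac{L_f(2s)L_f(s+w)}{\zeta(3s+w)}.
\end{equation}

For $(b,c)=1$ let $\cA_d(z,b/c)=\sum_mA(d,m)e(bm/c)m^{-z}$. This function is entire and of polynomial growth in vertical strips. For $\Re z<0$, the Voronoi formula \cite[Theorem 1.18]{MS} states that
\begin{equation}\label{voronoi}
\cA_d\Big(z,\frac bc\Big)=c\sum_\pm G_\pm(z)\sum_{r\mid cd}\sum_{m\geq1}\frac{A(r,m)}{rm}S\Big(d\bar b,\pm m;\frac{cd}r\Big)\Big(\frac{mr^2}{c^3d}\Big)^z,
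\end{equation}
where (see \cite[Section 2.2]{BKY})
$$G_\pm(z)=(2\pi)^{3z-2}\frac{\Gamma(K+1-z)}{\Gamma(K+z)}\Gamma(1-z)e^{\mp i\pi z/2}.$$
In particular $L_f(z)=(G_+(z)+G_-(z))L_f(1-z)$.

We let $g$ range over the whole spectrum of level one, which consists of:
\begin{itemize}
\item holomorphic forms $g\in B_{2j+2}$, for which we put $it_g=j+\h$;
\item Hecke--Maass cusp forms, with spectral parameter $t_g\in\mathbb R$ and parity $\epsilon_g=\pm1$;
\item Eisenstein series $g=E_t$, with $t_g=t\in\mathbb R$, $\epsilon_g=1$ and $\lambda_g(n)=\sum_{ab=n}(a/b)^{it}$.
\end{itemize}
We write
$$\int X(g)\,dg:=\sum_{g\text{ cuspidal}}\frac{X(g)}{L(1,\sym^2g)}+\frac1{2\pi}\int_{\mathbb R}\frac{X(E_t)}{|\zeta(1+2it)|^2}\,dt$$
and
$$L(s,g)=\sum_n\frac{\lambda_g(n)}{n^s},\qquad L_f(s,g):=L(s,\sym^2f\times g)=\sum_{d,m}\frac{A(d,m)\lambda_g(m)}{(d^2m)^s}.$$
For cuspidal $g$ both functions are entire. For $g=E_t$ they equal $\zeta(s+it)\zeta(s-it)$ and $L_f(s+it)L_f(s-it)$. In all cases, by \cite{KZ,KS,Lap},
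\begin{equation}\label{positive}
L(\h,g)\geq0\qquad\text{and}\qquad L_f(\h,g)\geq0.
\end{equation}

If $g\in B_\ell$, the root number of $L(s,g)$ is $i^\ell$. That of $L_f(s,g)$ is $i^\ell$ for $\ell\geq2k$ and $-i^\ell$ for $\ell<2k$. For an odd Maass form, $L(\h,g)=0$.

\begin{lem}\label{edge}
We have $L_f'(1)/L_f(1)\ll\log k$ and $L_f(1)\asymp\exp\big(\sum_{p\leq k}A(p,1)/p\big)$.
\end{lem}
\begin{proof}
Let $1\leq\sigma\leq\sigma_1=1+1/\log k$. The Hadamard product gives
$$\frac{L_f'}{L_f}(\sigma)=\sum_\rho\Re\frac1{\sigma-\rho}+O(\log k),$$
where $\rho$ runs over the nontrivial zeros. These satisfy $|1-\rho|\gg1/\log k$ by \cite{GHL} and \cite[Theorem 5.44]{IK}. Hence $0\leq\Re\frac1{\sigma-\rho}\ll\Re\frac1{\sigma_1-\rho}$. At $\sigma_1$ the left-hand side is $O(\log k)$ by Deligne's bound, so the same holds throughout $[1,\sigma_1]$. Thus $L_f(1)\asymp L_f(\sigma_1)$, and the Euler product at $\sigma_1$ gives the second claim.
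\end{proof}

\section{Relation to $L$-functions and Heuristics}
Define a measure $\mu_f$ on $\mathbb R$ by
$$\int\varphi\,d\mu_f=\frac{\pi^4}{6L_f(1)^2}\int_{g\text{ not holomorphic}}\varphi(t_g)\,L_f(\h,g)L(\h,g)\,dg.$$
It is nonnegative by \eqref{positive}. For integers $n\geq0$ put $p_n(t)=|\Gamma(n+\h+it)|^2/n!^2$.

\begin{lem}\label{watson}
We have
\begin{equation}\label{watsonhol}
M(f)=\frac{\pi^2}{12L_f(1)^2}\sumh_{g\in B_{2k}}L_f(\h,g)L(\h,g)
\end{equation}
and
\begin{equation}\label{watsonmaass}
\int p_K\,d\mu_f=M(f)-1,\qquad\int(\tfrac14+t^2)\,p_K\,d\mu_f=\frac k2M(f).
\end{equation}
\end{lem}
\begin{proof}
We use Watson's formula as recorded in \cite[Section 2.3]{BKY}. Expanding $f^2$ in $B_{2k}$ gives \eqref{watsonhol}. For $\phi=|F|^2$ and an $L^2$-normalized Maass form $g$, the formula reads
$$|\langle\phi,g\rangle|^2=\frac{\pi^3}2\,p_K(t_g)\frac{L_f(\h,g)L(\h,g)}{L_f(1)^2L(1,\sym^2g)}.$$
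The same expression gives $\frac1{4\pi}|\langle\phi,E_t\rangle|^2$ if $L(1,\sym^2g)$ is replaced by $2\pi|\zeta(1+2it)|^2$. By Parseval, the integrals in \eqref{watsonmaass} therefore equal $M(f)-1$ and $\frac\pi3\|\nabla\phi\|_2^2$.

Let $\Delta=y^2(\partial_x^2+\partial_y^2)$. Away from the zeros of $f$ we have $\Delta\log\phi=-k$, so $|\nabla\phi|^2-\phi\Delta\phi=k\phi^2$ everywhere. Integrating over $\mathbb X$ gives $2\|\nabla\phi\|_2^2=k\|\phi\|_2^2$.
\end{proof}

Our identity involves the positive weights
$$H(t)=\sum_{n=0}^{K-1}\frac{p_n(t)}{K+n}+\sum_{n=0}^\infty\frac{n!}{(K)_{n+1}}p_n(t),\qquad c_j=\frac{(K-1)!^2}{(K-1-j)!\,(K+j)!}\quad(0\leq j<K),$$
and the finite sum of central derivatives
$$\mathcal D_f=\frac{\pi^4}{3L_f(1)^2}\sum_{\substack{0\leq j<K\\ j\text{ even}}}\Big(2c_j+\frac{1_{j=K-1}}{2K-1}\Big)\sum_{g\in B_{2j+2}}\frac{L_f(\h,g)L'(\h,g)}{L(1,\sym^2g)}.$$

\begin{thm}\label{identity}
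For every $f\in B_k$ we have, unconditionally,
$$2\int H\,d\mu_f+\mathcal D_f=R_f,$$
where
$$R_f=4\psi(K)+2\psi(2K)+8\frac{L_f'}{L_f}(1)-8\frac{\zeta'}{\zeta}(2)-8\log2\pi-2\gamma.$$
\end{thm}

Both $H$ and $p_K$ have size about $1/k$ when $t\asymp\sqrt k$, so the first term is a smoothed form of $M(f)$. Thus a large fourth moment forces $\mathcal D_f$ to be very negative.

\begin{remark}
The following heuristic is not used in the proofs. The standard moment conjectures suggest that the term $1_{j=K-1}$ contributes about $4\log k$ to $\mathcal D_f$, and that the range $j\ll\sqrt k$ contributes about $2\log k$. Their sum matches the leading term $6\log k$ of $R_f$. One should therefore not expect to remove the logarithm from Theorem \ref{main} using only the sign of $\mathcal D_f$.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{Trace Formulas}
Put $\cJ_j(v)=\Gamma(j+\h+v)/\Gamma(j+\tfrac32-v)$. For $j\geq1$ we have $J_{2j+1}(x)=\frac1{2\pi i}\int_{(-1)}\cJ_j(v)(x/2)^{-2v}\,dv$. Define
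$$\cK_+(v,g)=\Gamma(it_g-v)\Gamma(-it_g-v)\cos\pi v,\qquad\cK_-(v,g)=\epsilon_g\Gamma(it_g-v)\Gamma(-it_g-v)\cosh\pi t_g.$$
For $g\in B_{2j+2}$ this means $\cK_-=0$ and
\begin{equation}\label{Khol}
\cK_+(v,g)=(-1)^{j+1}\pi\frac{\Gamma(j+\h-v)}{\Gamma(j+\frac32+v)}.
\end{equation}

\begin{lem}\label{trace}
Let $\Psi$ be holomorphic and $O((1+|v|)^{-20})$ in $|\Re v|\leq2$. Let $\Phi=\Psi+\sum_{j\geq3}a_j\cJ_j$, where the sum is finite, and is empty for the sign $-$ below. Then
\begin{multline*}
\frac1{2\pi i}\int_{(-1)}\Phi(v)\sum_c\frac{S(m,\pm n;c)}c\Big(\frac{4\pi^2mn}{c^2}\Big)^{-v}dv\\
=\frac{1_{m=n}}{2\pi}\sum_j(-1)^ja_j+\int\lambda_g(m)\lambda_g(n)\Big(\frac1{2\pi i}\int_{(-1/4)}\Phi(v)\cK_\pm(v,g)\,dv\Big)dg.
\end{multline*}
\end{lem}
\begin{proof}
For $\Phi=\Psi$ this is Kuznetsov's formula \cite[Theorems 2.3 and 2.5]{Mot} for the function $\varphi(x)=\frac1{2\pi i}\int_{(0)}\Psi(v)(x/2)^{-2v}dv$. In our normalization its transforms are
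$$\frac{\pi i}{\sinh\pi t}\int_0^\infty(J_{2it}(x)-J_{-2it}(x))\varphi(x)\frac{dx}x\qquad\text{and}\qquad4\epsilon_g\cosh\pi t\int_0^\infty K_{2it}(x)\varphi(x)\frac{dx}x.$$
The Mellin transforms of the Bessel functions turn these into the stated integrals.

For $\Phi=\cJ_j$ the lemma is Petersson's formula in weight $2j+2$. Indeed, if $t_g$ is real, then $\cJ_j\cK_+$ is holomorphic and $O(|v|^{-2})$ in $\Re v\leq-1/4$, so the inner integral vanishes. If $g\in B_{2j'+2}$, then $\cJ_j\cK_+$ is a rational function of degree $-2$. Its poles lie on one side of the contour unless $j'=j$, in which case the inner integral is $(-1)^{j+1}\pi/(2j+1)$.
\end{proof}

\subsection{Setup}
Let $\mathcal U$ be the set of $(s',w')\in\mathbb C^2$ whose real parts lie in $(0.49,3.01)$ and whose imaginary parts lie in $(-0.01,0.01)$. Put
$$s=\frac{s'+w'}2,\qquad w=\frac{3s'-w'}2,\qquad\beta=s+s'-1.$$
The map $(s',w')\mapsto(s,w)$ is an involution, and $D(s,w)=D(s',w')$. Define
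\begin{gather*}
Q(v)=\frac{\Gamma(K-\h-\beta-v)\,\Gamma(K+s'+v)}{\Gamma(K+1-s'-v)\,\Gamma(K+\h+\beta+v)},\qquad\sigma_+(v)=\sin\pi(v+s),\qquad\sigma_-(v)=\sin\frac{\pi(s'-w')}2,\\
\Phi_\pm(v)=\frac1\pi Q(v)\Gamma(s'+v)\Gamma(w'+v)\sigma_\pm(v),\qquad h(g)=\sum_\pm\frac1{2\pi i}\int_{(-1/4)}\Phi_\pm(v)\cK_\pm(v,g)\,dv.
\end{gather*}
Since $K\geq11$, the functions $\Phi_\pm$ are holomorphic for $-\min(\Re s',\Re w')<\Re v<5$. We are proving an exact identity, so implied constants may depend on $f$ until the end of Section \ref{sec:centre}.

\begin{lem}\label{decay}
Locally uniformly in $\mathcal U$, we can write $\Phi_+=\Psi+\sum_{j=3}^{32}a_j\cJ_j$, where $\sum_j(-1)^ja_j=1$ and $\Psi(v)\ll|v|^{-20}$ for $-2\leq\Re v\leq17/4$, $|\Im v|\geq1$. Moreover $h(g)\ll(1+|t_g|)^{-9}$.
\end{lem}
\begin{proof}
We have
$$\frac{\Phi_+(v)}{\cJ_0(v)}=(\h-v)\,Q(v)\,\frac{\Gamma(s'+v)\Gamma(w'+v)}{\Gamma(\h+v)^2}\,\frac{\sin\pi(v+s)}{\cos\pi v}.$$
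As $\Im v\to\pm\infty$, Stirling's formula gives the leading term
$$(-v)^{1/2-s}\,v^{1/2-s}\,v^{2s-1}\,e^{\mp i\pi(s-1/2)}=1.$$
Hence the quotient has an asymptotic expansion in powers of $1/v$ that begins with $1$ and has the same coefficients in both directions.

The functions $\cJ_j/\cJ_0=(\h+v)_j/(\frac32-v)_j$ with $3\leq j\leq32$ are linearly independent. They therefore span all functions $P(v)(\h+v)_3/(\frac32-v)_{32}$, where $P$ is a polynomial of degree at most $29$. So a linear combination of them matches the first $30$ terms of the expansion. As $\cJ_0(v)\ll|v|^{2\Re v-1}$ and $\cJ_j/\cJ_0\to(-1)^j$, the first claim follows.

To bound $h(g)$ we may assume $|t_g|>40$. The $\cJ_j$ then contribute nothing, by the proof of Lemma \ref{trace}. The function $\Phi_-$ decays exponentially. In the integrals of $\Psi\cK_+$ and $\Phi_-\cK_-$, move the contour to $\Re v=17/4$. For real $t_g$ we cross poles at $v=n\pm it_g$, $0\leq n\leq4$, with residues $O(|t_g|^{-20})$. For holomorphic $g$ we cross none. On the new line, Stirling's formula shows that $\cK_\pm\ll|t_g|^{-19/2}$ if $|\Im v|\leq|t_g|/2$, and $\cK_\pm\ll1$ otherwise. This proves the bound.
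\end{proof}

\subsection{Reciprocity in Weight $2k-2$}
Write $h_\alpha$ for the function $h$ at $(s',w')=(\h,\h+2\alpha)$. At this point $(s,w)=(\h+\alpha,\h-\alpha)$ and $\beta=\alpha$.

\begin{lem}\label{reciprocity}
For $0<\alpha<1/4$ we have
\begin{equation}\label{recip}
-\sumh_{g\in B_{2K}}L_f(\h+\alpha,g)L(\h-\alpha,g)=T(\alpha)+2\pi\int L_f(\h,g)L(\h+2\alpha,g)h_\alpha(g)\,dg,
\end{equation}
where
\begin{gather*}
T(\alpha)=(2\pi)^{-2\alpha}\frac{\Gamma(K+\alpha)}{\Gamma(K-\alpha)}\frac{L_f(1+2\alpha)^2}{\zeta(2+4\alpha)}+4\pi\frac{L_f(1-2\alpha)L_f(2\alpha)}{\zeta(2-4\alpha)}I(\alpha),\\
I(\alpha)=\frac1{2\pi i}\int_{(0)}\frac{\Gamma(K-2\alpha-y)\Gamma(K+\alpha+y)}{\Gamma(K+1-\alpha-y)\Gamma(K+2\alpha+y)}\Gamma(\alpha+y)\Gamma(\alpha-y)\sin\pi y\,dy.
\end{gather*}
The integral over $g$ converges absolutely and uniformly for complex $\alpha$ near $0$.
\end{lem}
\begin{proof}
We begin with $(s',w')$, and hence $(s,w)$, close to $(3,3)$. Put
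$$Z_\pm(s,w;u)=\sum_{c,d,m,n}\frac{A(d,m)}{d^{2s}m^sn^w}\frac{S(m,\pm n;c)}c\Big(\frac{4\pi^2mn}{c^2}\Big)^{-u},$$
which converges absolutely for $\Re u$ near $-1$. Since $K$ is odd, Petersson's formula gives
\begin{equation}\label{start}
\mathcal M(s,w):=\sumh_{g\in B_{2K}}L_f(s,g)L(w,g)=D(s,w)-\frac{2\pi}{2\pi i}\int_{(-1)}\cJ_{K-1}(u)Z_+(s,w;u)\,du.
\end{equation}

\emph{Step 1: a functional equation.} Opening the Kloosterman sum, we get
\begin{equation}\label{opened}
Z_+(s,w;u)=(2\pi)^{-2u}\sum_{c,d}\frac{c^{2u-1}}{d^{2s}}\sums_{b\bmod c}\cA_d\Big(s+u,\frac{\bar b}c\Big)\sum_n\frac{e(bn/c)}{n^{w+u}}.
\end{equation}
Each term $(c,d)$ continues meromorphically in $u$. Its only possible pole is at $u=1-w$, and this occurs only for $c=1$. Put $v=-\beta-u$, so that $s+u=1-s'-v$ and $w+u=1-w'-v$. On the line $\Re v=-1$ both have real part close to $-1$. There we apply Hurwitz's formula
$$\sum_n\frac{e(bn/c)}{n^z}=\Gamma(1-z)\sum_\pm e^{\pm i\pi(1-z)/2}\sum_{\substack{l\geq1\\ l\equiv\pm b\ (c)}}\Big(\frac{2\pi l}c\Big)^{z-1}\qquad(\Re z<0)$$
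and then \eqref{voronoi}. The four choices of signs combine in pairs, and \eqref{opened} becomes
\begin{multline*}
\frac{(2\pi)^{-2v}}{\pi}\,\frac{\Gamma(K+s'+v)}{\Gamma(K+1-s'-v)}\Gamma(s'+v)\Gamma(w'+v)\\
\times\sum_\pm\sigma_\pm(v)\sum_{c,d}\sum_{(l,c)=1}\sum_{r\mid cd}\sum_m\frac{A(r,m)\,S(dl,\pm m;cd/r)}{r^{2s'}m^{s'+v}(dl)^{w'+v}(cd/r)^{1-2v}}.
\end{multline*}
Put $N=dl$ and $C=cd/r$. Every triple $(N,C,r)$ of positive integers occurs exactly once, because $(l,c)=1$ forces $d=(N,Cr)$. Hence on this line
$$\cJ_{K-1}(u)Z_+(s,w;u)=\sum_\pm\Phi_\pm(v)Z_\pm(s',w';v).$$

\emph{Step 2: the dual spectral sum.} On the lines $\Re u=-1$ and $\Re v=-1$, the term $(c,d)$ of $\cJ_{K-1}Z_+$ is $O((cd)^{-3/2}|u|^{-2})$, by the trivial bound for Kloosterman sums. By Phragm\'en--Lindel\"of we may move the contour in \eqref{start} from the first line to the second, term by term. The residues at $u=1-w$ add up to $(2\pi)^{2w-2}\cJ_{K-1}(1-w)D(s,1-w)$.

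Now apply Lemma \ref{trace}, as Lemma \ref{decay} permits. Its diagonal term contributes $-D(s',w')$ to \eqref{start}, and this cancels $D(s,w)$. We obtain
\begin{equation}\label{large}
-\mathcal M(s,w)=(2\pi)^{2w-1}\frac{\Gamma(K+\h-w)}{\Gamma(K-\h+w)}D(s,1-w)+2\pi\int L_f(s',g)L(w',g)h(g)\,dg.
\end{equation}

\emph{Step 3: continuation.} For cuspidal $g$, convexity and \cite{HL} give
$$\frac{L_f(s',g)L(w',g)}{L(1,\sym^2g)}\ll(1+|t_g|)^5$$
in $\mathcal U$. By Lemma \ref{decay} and Weyl's law, the cuspidal part of \eqref{large} converges locally uniformly in $\mathcal U$. With $z=it$, the Eisenstein part of the integral over $g$ is
$$\frac1{2\pi i}\int_{(0)}\frac{L_f(s'+z)L_f(s'-z)\zeta(w'+z)\zeta(w'-z)}{\zeta(1+2z)\zeta(1-2z)}h(E_{-iz})\,dz.$$
It converges locally uniformly for $\Re w'\neq1$, and $h(E_{-iz})$ is even and holomorphic for $|\Re z|<1/4$.

Let $w'$ cross the line $\Re w'=1$ with $\Im w'\neq0$. The poles $z=\pm(1-w')$ then cross the contour. So the continuation equals the same integral plus
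\begin{equation}\label{polar}
2\,\frac{L_f(1+s'-w')L_f(s'+w'-1)}{\zeta(3-2w')}\,h_*,
\end{equation}
where $h_*$ is the value of $h(E_{-iz})$ at $z=1-w'$. We have
$$\sigma_+(v)\cos\pi v-\sigma_-(v)\cos\pi w'=\sin\pi(v+w')\cos\pi\Big(v+\frac{s'-w'}2\Big),$$
so the reflection formula gives
$$h_*=\frac1{2\pi i}\int Q(v)\Gamma(s'+v)\Gamma(w'-1-v)\cos\pi\Big(v+\frac{s'-w'}2\Big)dv.$$
The integrand is $O(|v|^{-2})$, and we may use any line with $-\Re s'<\Re v<\Re w'-1$. Thus $h_*$ is holomorphic in the convex part of $\mathcal U$ where $\Re w'<1<\Re(s'+w')$. This part contains $(\h,\h+2\alpha)$, and there the substitution $v=y+\alpha-\h$ gives $h_*=I(\alpha)$. Now \eqref{large} and \eqref{polar} yield \eqref{recip}.
\end{proof}

\subsection{Expansion at the Central Point}\label{sec:centre}

\begin{lem}\label{weights}
As $\alpha\to0$, the following hold.
\begin{enumerate}
\item If $g\in B_{2j+2}$ with $j<K$, then $h_\alpha(g)=-\pi c_j+O(\alpha)$.
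\item If $g\in B_{2j+2}$ with $j\geq K$, then $h_\alpha(g)=O(\alpha^2)$.
\item If $t_g$ is real, then $h_0(g)=0$. If also $\epsilon_g=1$, then $h_\alpha(g)=-\pi\alpha H(t_g)+O(\alpha^2)$.
\end{enumerate}
\end{lem}
\begin{proof}
For fixed $g$ the integrands defining $h_\alpha(g)$ are $O(|v|^{-2})$, uniformly for small complex $\alpha$. So we may differentiate under the integral sign. We have
$$\Phi_+(v)=\frac{\Gamma(K-\h-\alpha-v)\Gamma(K+\h+v)}{\pi\,\Gamma(K+\h-v)\Gamma(K+\h+\alpha+v)}\Gamma(\h+v)\Gamma(\h+2\alpha+v)\cos\pi(v+\alpha).$$
At $\alpha=0$ this equals
$$\Phi_0(v)=\frac1{K-\h-v}\,\frac{\Gamma(\h+v)}{\Gamma(\h-v)}.$$
Since $\pi\tan\pi v=\psi(\h+v)-\psi(\h-v)$, the logarithmic derivative in $\alpha$ at $0$ is the rational function
\begin{align*}
\vartheta(v)&=-\psi(K-\h-v)-\psi(K+\h+v)+2\psi(\h+v)-\pi\tan\pi v\\
&=-\sum_{n=0}^{K-2}\frac1{n+\h-v}-\sum_{n=0}^{K-1}\frac1{n+\h+v}.
\end{align*}

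If $g\in B_{2j+2}$, then \eqref{Khol} gives
$$\Phi_0\cK_+=\frac{(-1)^{j+1}\pi\,(\h-v)_j}{(K-\h-v)(\h+v)_{j+1}}.$$
Close the contour to the right. For $j<K$, the pole at $v=K-\h$ gives $(-1)^{j+1}\pi(1-K)_j/(K)_{j+1}=-\pi c_j$. For $j\geq K$, the zeros of $(\h-v)_j$ cancel this pole and all the poles of $\vartheta$ on the right. This proves (1) and (2).

If $t=t_g$ is real, then
$$\Phi_0\cK_+=\frac{\pi\,\Gamma(it-v)\Gamma(-it-v)}{(K-\h-v)\Gamma(\h-v)^2}$$
is holomorphic and $O(|v|^{-2})$ in $\Re v\leq-1/4$. Close the contour to the left. The integral of $\Phi_0\cK_+$ vanishes, and the poles of $\vartheta$ give
$$\frac1{2\pi i}\int_{(-1/4)}\Phi_0\cK_+\vartheta\,dv=-\pi\sum_{n=0}^{K-1}\frac{p_n(t)}{K+n}.$$

The function $\Phi_-$ vanishes at $\alpha=0$. Its derivative there is
$$-\frac{\Gamma(\h+v)^2}{K-\h-v}=-\sum_{n\geq0}\frac{\Gamma(\h+v)\Gamma(n+\h+v)}{(K)_{n+1}},$$
by the factorial series $1/(x-a)=\sum_n(a)_n/(x)_{n+1}$. We may integrate termwise, since $|\Gamma(n+\h+v)|\leq\Gamma(n+\frac14)$ on the contour. Barnes' first lemma and $|\Gamma(\h+it)|^2=\pi/\cosh\pi t$ give
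$$\frac1{2\pi i}\int_{(-1/4)}\Gamma(\h+v)\Gamma(n+\h+v)\cK_-(v,g)\,dv=\epsilon_g\pi\,n!\,p_n(t).$$
Adding the two contributions proves (3).
\end{proof}

\begin{lem}\label{mainterm}
Let $C_f=L_f(1)^2/\zeta(2)$. As $\alpha\to0^+$, we have $T(\alpha)=\alpha C_fR_f+O(\alpha^2)$.
\end{lem}
\begin{proof}
We omit terms $O(\alpha^2)$ throughout. Move the contour in $I(\alpha)$ to $\Re y=\h$. The pole at $y=\alpha$ contributes
$$\frac{\Gamma(K-3\alpha)\Gamma(K+2\alpha)}{\Gamma(K+1-2\alpha)\Gamma(K+3\alpha)}\Gamma(2\alpha)\sin\pi\alpha=\frac\pi{2K}\Big(1+\alpha\Big(\frac2K-2\psi(K)-2\gamma\Big)\Big).$$
The remaining integral is holomorphic at $\alpha=0$ and equals
$$\frac1{2\pi i}\int_{(1/2)}\frac{-\pi}{y(K-y)}\big(1+\alpha U(y)+\alpha V(y)\big)\,dy,$$
where
$$U(y)=\psi(y)-\psi(K+y)+\frac1y,\qquad V(y)=\psi(1-y)+\psi(K+1-y)-2\psi(K-y).$$
Close the contour to the right for $1+\alpha U$ and to the left for $V$. The result is
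$$-\frac\pi K\big(1+\alpha U(K)+\alpha V(0)\big)=-\frac\pi K\Big(1+\alpha\Big(\frac2K-\psi(2K)-\gamma\Big)\Big).$$
Therefore
$$I(\alpha)=-\frac\pi{2K}\Big(1+\alpha\Big(2\psi(K)-2\psi(2K)+\frac2K\Big)\Big).$$
The functional equation gives
$$L_f(2\alpha)=\frac K{2\pi^2}\Big(1+\alpha\Big(6\log2\pi+2\gamma-4\psi(K)-\frac2K\Big)\Big)L_f(1-2\alpha).$$
Put $\Lambda=4(L_f'/L_f)(1)-4(\zeta'/\zeta)(2)$. The two terms of $T(\alpha)$ are then
\begin{gather*}
C_f\big(1+\alpha(\Lambda+2\psi(K)-2\log2\pi)\big),\\
-C_f\big(1+\alpha(-\Lambda-2\psi(K)-2\psi(2K)+6\log2\pi+2\gamma)\big).
\end{gather*}
Their sum is $\alpha C_fR_f$.
\end{proof}

\subsection{Proof of Theorems \ref{identity} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{identity}]
We compare the coefficients of $\alpha$ in \eqref{recip}. By uniform convergence we may do this for each $g$ separately. If $g\in B_{2j+2}$ with $j<K$, the root numbers show that $L_f(\h,g)=0$ for odd $j$ and $L(\h,g)=0$ for even $j$. Odd Maass forms contribute $O(\alpha^2)$, since $L(\h,g)=h_0(g)=0$. Lemmas \ref{weights} and \ref{mainterm} now give
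\begin{multline*}
\sumh_{g\in B_{2K}}L_f(\h,g)L'(\h,g)=C_fR_f-4\pi^2\sum_{\substack{0\leq j<K\\ j\text{ even}}}c_j\sum_{g\in B_{2j+2}}\frac{L_f(\h,g)L'(\h,g)}{L(1,\sym^2g)}\\
-2\pi^2\int_{g\text{ not holomorphic}}H(t_g)L_f(\h,g)L(\h,g)\,dg.
\end{multline*}
Dividing by $C_f=6L_f(1)^2/\pi^2$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $M=M(f)$, $\lambda=\frac14+t^2$ and $a=(K-1)/2$. Since $(n+1)^2p_{n+1}=(n^2+n+\lambda)p_n$, we have for $0\leq n<K$
$$\frac{(n+1)^2p_{n+1}}{K+n}-\frac{n^2p_n}{K+n-1}=\frac{p_n}{K+n}\Big(\lambda+\frac{n(K-1)}{K+n-1}\Big)\leq(\lambda+a)\frac{p_n}{K+n}.$$
Summing over $n$ gives $(\lambda+a)H\geq K^2p_K/(2K-1)\geq Kp_K/2$. By \eqref{watsonmaass},
$$\int(\lambda+a)p_K\,d\mu_f=\frac{K+1}2M+\frac{K-1}2(M-1)\leq KM.$$
The Cauchy--Schwarz inequality now yields
$$(M-1)^2\leq\int\frac{p_K}{\lambda+a}\,d\mu_f\int(\lambda+a)p_K\,d\mu_f\leq2M\int H\,d\mu_f.$$
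Hence $M\leq2+2\int H\,d\mu_f=2+R_f-\mathcal D_f$. We have $\psi(x)<\log x$ and
$$2+2\log2-8\frac{\zeta'}{\zeta}(2)-8\log2\pi-2\gamma=-7.91\ldots,$$
so, unconditionally,
$$M(f)+\mathcal D_f\leq6\log k+8\frac{L_f'}{L_f}(1)-7.$$
The hypothesis of the theorem and \eqref{positive} give $\mathcal D_f\geq0$. The last assertion follows from Lemma \ref{edge}.
\end{proof}

\section{Proof of Theorem \ref{second}}
In this section constants may depend on $\delta$ and $B$, but not on $f$, and we may assume that $k$ is large. We regard $L_f(\h,g)$ as a nonnegative weight on $B_{2k}$. We first show that the eigenvalues $\lambda_g(p)$ behave independently under this weight.

\subsection{A Twisted First Moment}
Define the multiplicative function $\varrho(n)=n^{-1/2}\sum_{r\mid n}\mu(r)A(n/r,1)/r$.

\begin{lem}\label{twisted}
Assume \eqref{subconvex}. There is a constant $B_1$ such that, for all $n\geq1$,
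$$\sumh_{g\in B_{2k}}L_f(\h,g)\lambda_g(n)=2L_f(1)\varrho(n)+O(n^{B_1}k^{-\delta}).$$
\end{lem}
\begin{proof}
Let $B_0=\lceil B\rceil+10$. For $g\in B_{2k}$ the functional equation gives
$$L_f(\h,g)=\frac2{2\pi i}\int_{(B_0)}L_f(\h+\xi,g)Y(\xi)\,d\xi,\qquad Y(\xi)=\frac{\Gamma(1+\xi)\Gamma(k+\xi)\Gamma(2k-1+\xi)}{(2\pi)^{3\xi}\,\Gamma(k)\Gamma(2k-1)}\frac{e^{\xi^2}}\xi.$$
If $\Re z\geq1$, $\Re(z+\xi)\geq1$ and $\Re\xi$ is bounded, then Stirling's formula gives
\begin{equation}\label{stirling}
\Gamma(z+\xi)/\Gamma(z)\ll|z|^{\Re\xi}e^{O(|\xi|)}.
\end{equation}
So $Y(\xi)\ll k^{2\Re\xi}e^{-|\xi|^2/2}$ on the lines $\Re\xi=B_0$ and $\Re\xi=-1/4$.

With $s=\h+\xi$, Petersson's formula gives
$$\sumh_{g\in B_{2k}}L_f(s,g)\lambda_g(n)=n^{-s}\sum_d\frac{A(d,n)}{d^{2s}}+\mathcal O(s),$$
where
$$\mathcal O(s)=\frac{2\pi}{2\pi i}\int_{(-1)}\cJ_{k-1}(u)(4\pi^2n)^{-u}\sum_{c,d}\frac{c^{2u-1}}{d^{2s}}\sums_{b\bmod c}e\Big(\frac{n\bar b}c\Big)\cA_d\Big(s+u,\frac bc\Big)du.$$
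In the diagonal term we use \eqref{hecke} and move to $\Re\xi=-1/4$. The pole at $\xi=0$ gives the main term, and the new integral is $O(n^{O(1)}k^{-\delta})$ by \eqref{subconvex}. It remains to prove that
\begin{equation}\label{goal}
\mathcal O(s)\ll e^{O(|\xi|)}n^{O(1)}k^{-2B_0-\delta}\qquad(\Re\xi=B_0).
\end{equation}
From now on we absorb factors $e^{O(|\xi|)}$ in the symbol $\ll$.

Put $z=s+u$. As in Step 2 of Lemma \ref{reciprocity}, we move the contour termwise to $\Re z=-1/2$ and apply \eqref{voronoi}. The powers of $c$ and $d$ combine to $(cd)^{-2s-z}$, and everything converges absolutely. With $C=cd/r$, the exponential sums combine to
$$\sum_{cd=Cr}\ \sums_{b\bmod c}e\Big(\frac{n\bar b}c\Big)S(d\bar b,\pm m;C)=\sums_{x\bmod C}e\Big(\frac{\pm m\bar x}C\Big)\sum_{c\mid Cr}\ \sums_{b\bmod c}e\Big(\frac{b(n+rx)}c\Big).$$
The last double sum is $Cr$ if $Cr\mid n+rx$, and $0$ otherwise. So the whole expression vanishes unless $n=rq$ with $(q,C)=1$, in which case it equals $Cr\,e(\mp m\bar q/C)$. Thus
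$$\mathcal O(s)=(2\pi)^{2s-1}n^s\sum_\pm\sum_{rq=n}\sum_{(C,q)=1}\frac{C}{(Cr)^{2s}}\sum_m\frac{A(r,m)}me\Big(\frac{\mp m\bar q}C\Big)I_\pm\Big(\frac m{qC}\Big),$$
where
\begin{gather*}
I_\pm(y)=\frac1{2\pi i}\int_{(-1/2)}\Omega(z)\Gamma(1-z)e^{\mp i\pi z/2}(2\pi y)^z\,dz,\\
\Omega(z)=\frac{\Gamma(K+z-\xi)\,\Gamma(k-z)}{\Gamma(K+z)\,\Gamma(k-z+1+\xi)}.
\end{gather*}

By \eqref{stirling}, $\Omega(z)\ll(k+|z|)^{-1-2B_0}$ for $|\Re z|\leq k/2$. Write $\Omega(z)=\int_0^\infty\omega(x)x^{z-1}dx$. Mellin inversion on the lines $\Re z=\pm k/2$ gives
\begin{equation}\label{omega}
x^\nu\omega^{(\nu)}(x)\ll k^{\nu-2B_0}e^{-k|\log x|/2}\qquad(0\leq\nu<2B_0).
\end{equation}
For $\Re X>0$ we have $\frac1{2\pi i}\int_{(-1/2)}\Gamma(1-z)X^zdz=Xe^{-X}$. Apply this with $X=2\pi xye^{\mp i\theta}$, integrate against $\omega(x)\,dx/x$, and let $\theta\uparrow\pi/2$. By dominated convergence,
$$I_\pm(y)=\mp2\pi iy\,e(\pm y)W_\pm(y),\qquad W_\pm(y)=\int_0^\infty\omega(x)e(\pm y(x-1))\,dx.$$
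Since $\bar q/C+\bar C/q\equiv1/(qC)\pmod1$, we obtain
\begin{equation}\label{dual}
\mathcal O(s)=(2\pi)^{2s}n^s\sum_\pm\sum_{rq=n}\frac{\mp i}q\sum_{(C,q)=1}\frac1{(Cr)^{2s}}\sum_mA(r,m)e\Big(\frac{\pm m\bar C}q\Big)W_\pm\Big(\frac m{qC}\Big).
\end{equation}

Integration by parts and \eqref{omega} give $y^\nu W_\pm^{(\nu)}(y)\ll k^{-1-2B_0}(1+y/k)^{-2}$ for $\nu\leq B_0$. So the Mellin transform of $W_\pm$ is $\ll k^{\Re z-1-2B_0}|z|^{-B_0}$ for $\h\leq\Re z\leq\frac32$. We also have
$$\cA_r(\h+it,\pm\bar C/q)\ll n^{O(1)}k^{1/2-\delta}(1+|t|)^B.$$
To see this, write $m=m_1m_2$ with $m_1\mid n^\infty$ and $(m_2,n)=1$, expand the additive character as a function of $m_2$ in Dirichlet characters modulo $n$, and use \eqref{subconvex}. The sum over $m_1$ and the missing Euler factors cost $n^{O(1)}$.

By Mellin inversion on $\Re z=\h$, the sum over $m$ in \eqref{dual} is therefore $\ll n^{O(1)}C^{1/2}k^{-2B_0-\delta}$. The sum over $C$ converges, and \eqref{goal} follows.
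\end{proof}

The main term has a probabilistic meaning. The Euler factor of $L_f(\h,g)$ at $p$ is a positive function of $\lambda_g(p)\in[-2,2]$. Let $X_p$ be independent random variables whose densities with respect to the Sato--Tate measure are proportional to these functions. Define $X(n)$ from the $X_p$ by the Hecke relations. Orthonormality of the Chebyshev polynomials and \eqref{hecke} give $\E X(n)=\varrho(n)$. In particular
\begin{equation}\label{means}
\E X_p=A(p,1)p^{-1/2}+O(p^{-3/2}),\qquad\E X_p^2=1+O(1/p).
\end{equation}

Any polynomial in the $X_p$ can be written as $N=\sum_nb_nX(n)$. Let $N(g)$ be its value at $X_p=\lambda_g(p)$. Put $\|N\|=\sum_n|b_n|d(n)n^{B_1}$, where $d(n)$ is the divisor function. This norm is submultiplicative by the Hecke relations, and Lemma \ref{twisted} gives
\begin{equation}\label{model}
\sumh_{g\in B_{2k}}L_f(\h,g)N(g)=2L_f(1)\,\E N+O(k^{-\delta}\|N\|).
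\end{equation}

\subsection{A Majorant for $L(1/2,g)$}
We follow \cite{Har}, using truncated exponentials as in \cite{RS}. Let $\eta>0$ be a small constant and $J_0$ a large integer, both to be chosen. Put $x_i=k^{e^{-i}}$ and $\tau_i=e^{3i/4}$. Let $J$ be the least index with $x_J\leq\log k$, so that $e^J\asymp\log k/\log\log k$. For $J_0\leq l\leq J$ and $i\geq l$ define
$$w_l(y)=y^{-1/\log x_l}\max\Big(0,1-\frac{\log y}{\log x_l}\Big),\qquad P_{i,l}=\sum_{x_{i+1}<p\leq x_i}\Big(\frac{X_p}{\sqrt p}w_l(p)+\frac{X_p^2-2}{2p}w_l(p^2)\Big).$$
Under RH for $L(s,g)$, Soundararajan's inequality in the form \cite[Theorem 2.1]{Cha} gives
\begin{equation}\label{chandee}
L(\h,g)\leq\exp\Big(\sum_{i\geq l}P_{i,l}(g)+C_1e^l\Big)
\end{equation}
with an absolute constant $C_1$. Here $e^l=\log k/\log x_l$, and higher prime powers contribute $O(1)$.

Let $E_m(y)=\sum_{\nu\leq m}y^\nu/\nu!$, which is positive on $\mathbb R$ when $m$ is even. Put $m_i=2\lceil5\tau_i\rceil$ and $r_j=\lceil\eta e^j\rceil$, and define
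$$N_j=U_j\prod_{i\geq j}E_{m_i}(P_{i,j}),\qquad U_{J_0}=1,\qquad U_j=\sum_{l=J_0}^{j-1}\Big(\frac{P_{j-1,l}}{\tau_{j-1}}\Big)^{2r_j}\quad(j>J_0).$$

\begin{lem}\label{majorant}
For every $g\in B_{2k}$ we have $L(\h,g)\ll\sum_{j=J_0}^Je^{C_1e^j}N_j(g)$. If $\eta$ is small and $J_0$ is large, then $\|N_j\|\leq k^{\delta/2}$ for all $j$, and
$$\sum_{j=J_0}^Je^{C_1e^j}\,\E N_j\ll L_f(1).$$
\end{lem}
\begin{proof}
For $i\geq J$ we trivially have $P_{i,l}(g)\ll\sqrt{\log k}=o(\tau_i)$. So there is a least $j\in[J_0,J]$ such that $|P_{i,l}(g)|\leq\tau_i$ for all $i\geq j$ and all admissible $l$. By minimality, $U_j(g)\geq1$. For $|y|\leq\tau_i$, Taylor's theorem gives $e^y\leq(1+O(e^{-\tau_i}))E_{m_i}(y)$. Hence \eqref{chandee} with $l=j$ gives $L(\h,g)\ll e^{C_1e^j}N_j(g)$. The other terms of the sum are nonnegative, which proves the first claim.

If $P_{i,l}\neq0$, then $x_i\geq2$ and $\|P_{i,l}\|\leq x_i^{O(1)}$. Therefore
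$$\|N_j\|\leq J\,x_{j-1}^{O(r_j)}\prod_{i\geq j}x_i^{O(m_i)}\leq J\,k^{O(\eta+e^{-J_0/4})}.$$
The constants in the exponents do not depend on $\eta$ or $J_0$, so the second claim follows.

The summands of $P_{i,l}$ are independent, have size $O(p^{-1/2})$, and have mean $O(1/p)$. Also $\sum_{x_{i+1}<p\leq x_i}1/p\ll1$. Hoeffding's inequality then gives $\E e^{2|P_{i,l}|}\ll1$ and $\E P_{i,l}^{2r}\leq(C_2r)^r$, with absolute constants. Jensen's inequality gives $\E e^{P_{i,l}}\gg1$. Since $|e^y-E_m(y)|\leq2^{-m}e^{2|y|}$, it follows that
$$\E E_{m_i}(P_{i,j})=(1+O(2^{-m_i}))\,\E e^{P_{i,j}}.$$

For $p\leq x_j$, both $w_j(p)$ and $w_j(p^2)$ are $1+O(\log p/\log x_j)$. So \eqref{means} gives
\begin{align*}
\prod_{i\geq j}\E e^{P_{i,j}}&\ll\exp\Big(\sum_{p\leq x_j}\frac{A(p,1)w_j(p)+\h w_j(p)^2-\h w_j(p^2)}p\Big)\\
&\ll\exp\Big(\sum_{p\leq x_j}\frac{A(p,1)}p\Big)\ll e^jL_f(1).
\end{align*}
The last step uses Lemma \ref{edge} and $A(p,1)\geq-1$.

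Finally, $U_j$ is independent of the other factors of $N_j$. For $j>J_0$ with $J_0$ large,
$$\E U_j\leq j\,(C_2r_j\tau_{j-1}^{-2})^{r_j}\leq j\exp(-\eta je^j/4).$$
The series $\sum_jje^j\exp\big((C_1-\eta j/4)e^j\big)$ converges, and this proves the third claim.
\end{proof}

\subsection{Completion of the Proof}
\begin{proof}[Proof of Theorem \ref{second}]
We have $Je^{C_1e^J}=k^{o(1)}$, and $L_f(1)\gg1/\log k$ by Lemma \ref{edge}. Since $L_f(\h,g)\geq0$, Lemma \ref{majorant} and \eqref{model} give
$$\sumh_{g\in B_{2k}}L_f(\h,g)L(\h,g)\ll L_f(1)^2+k^{-\delta/2+o(1)}\ll L_f(1)^2.$$
By \eqref{watsonhol}, $M(f)\ll1$.
\end{proof}

\end{document}
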